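# Sharp quantitative Thomas–Yau uniqueness, and uniqueness of singular limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yang Li proved that two homologous Lagrangian branes with nonzero $HF^0$ and Lagrangian angles of size $\epsilon$, one of which has bounded geometry, lie at Hausdorff distance $O(\epsilon^{1/(4n^2)})$. Under the same hypotheses we prove the optimal bound $O(\epsilon)$ for the Hausdorff distance, the flat norm and the varifold distance. We also determine the optimal Hausdorff estimate in terms of each $L^p$ norm of the angles. Finally, we prove Thomas–Yau uniqueness for two special Lagrangian limits with arbitrary singularities, provided one of them is indecomposable.

## 1. Introduction

### 1.1. Setting

Let $(X,\omega,J,g)$ be a compact Kähler manifold of complex dimension $n\ge2$ with a nowhere vanishing holomorphic $n$-form $\Omega$. There is a smooth function $\rho$ on $X$ such that $\Omega|_P=e^{-\rho}e^{i\theta}\mathrm{vol}_P$ on every oriented Lagrangian plane $P$.

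A *Lagrangian* $N$ will be a closed, smooth, embedded, oriented Lagrangian submanifold with a real lift $\theta_N$ of its angle. A *brane* is a Lagrangian with an unobstructed brane structure. Fix $\epsilon_0>0$, and call $N$ *almost calibrated* if $|\theta_N|\le\pi/2-\epsilon_0$. Then $\mathrm{Vol}(N)\le C\int_N\mathrm{Re}\,\Omega$, so the homology class bounds the volume.

A pair $(L,L')$ is *admissible* if:

- $L$ and $L'$ are almost calibrated branes;
- $[L]=[L']$ in $H_n(X;\mathbb Q)$;
- $HF^0(L,L')\ne0$ or $HF^0(L',L)\neq0$.

We call $L$ *$\Lambda$-regular* if it is connected, its second fundamental form is bounded by $\Lambda$, and its normal injectivity radius is at least $1/\Lambda$.

We use three distances:

- the Hausdorff distance $d_H$;
- the flat distance $\mathcal F(L-L')=\inf\{\mathbf M(A)+\mathbf M(B):L-L'=\partial A+B\}$, where $A,B$ are integral currents;
- the varifold distance $\mathbf F(L,L')=\sup_F|\int_LF(x,T_xL)-\int_{L'}F(x,T_xL')|$, where $F$ ranges over $1$-Lipschitz functions on the Grassmann bundle with $|F|\le1$.

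Let $\mathbf d(L,L')$ be their sum.

### 1.2. Known results

Thomas and Yau [TY] proved uniqueness of smooth special Lagrangian branes by a Floer-theoretic argument; see also [IJO]. Imagi [Im] extended this to irreducibly immersed special Lagrangians. To my knowledge, the best quantitative result is the following. References to [Li] follow the arXiv version.

**Theorem (Li [Li, Theorem 1.2]).** *Let $(L,L')$ be admissible, with $L$ $\Lambda$-regular. Suppose that*
$$\|\theta_L\|_{C^0}\le\epsilon\ll1,\qquad \mathrm{Vol}\{|\theta_{L'}|>\epsilon\}\ll\epsilon^n.$$
*Then*
$$\sup_L\mathrm{dist}(\cdot,L')\le C\epsilon^{\frac1{2n}},\qquad \sup_{L'}\mathrm{dist}(\cdot,L)\le C\epsilon^{\frac1{4n^2}},$$
$$\mathcal F(L-L')\le C\epsilon^{\frac1{4n}+\frac1{4n^2}},\qquad \mathbf F(L,L')\le C\epsilon^{\frac1{8n}}.$$

Li deduces that two special Lagrangian limits of isomorphic branes agree if one of them is a $C^2$ limit. He asks:

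- for the sharp Hausdorff exponent, including its $L^p$ variants (Question 2);
- whether the regularity bound on $L$ can be removed (Question 3);
- whether uniqueness holds when both limits are only varifold limits (Question 4).

### 1.3. New results

We measure the angle in the Lorentz norm $L^{n,1}$:
$$E(N)=\int_0^\infty\mathrm{Vol}\{|\theta_N|>s\}^{1/n}\,ds .$$
Minkowski's inequality gives $\|\theta_N\|_{L^n}\le E(N)$.

**Theorem A.** *An admissible pair satisfies*
$$\mathbf d(L,L')\le C\big(E(L)+E(L')\big)$$
*in each of the following cases.*

*(a) $L$ is $\Lambda$-regular. Here $C=C(X,\epsilon_0,\Lambda)$.*

*(b) $\mathcal F(L-S_0)\le\delta_0$, where $S_0$ is a closed, connected, smooth embedded special Lagrangian. Here $\delta_0>0$ and $C$ depend only on $X,\epsilon_0,S_0$.*

In (b), neither $L$ nor $L'$ is subject to a curvature bound, and $S_0$ need not carry a brane structure.

**Corollary B.** *Let $(L,L')$ be as in Theorem A.*

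*(i) If $\|\theta_L\|_{C^0}\le\epsilon$ and $\mathrm{Vol}\{|\theta_{L'}|>\epsilon\}\le\epsilon^n$, then $\mathbf d(L,L')\le C\epsilon$. Thus all four exponents in Li's theorem can be replaced by $1$, and this is optimal for each of them.*

*(ii) If $\sigma=\|\theta_L\|_{L^p}+\|\theta_{L'}\|_{L^p}\le\frac12$, then*
$$\mathbf d(L,L')\le C_p\begin{cases}\sigma^{p/n},&0<p<n,\\ \sigma\,(\log\frac1\sigma)^{1-1/n},&p=n,\\ \sigma,&n<p\le\infty.\end{cases}$$
*For $d_H$, each of these rates is optimal, including the logarithm.*

The volume hypothesis is printed in [Li] without the absolute value, but it is used two-sidedly in Lemma 2.7 there. Under the one-sided reading, the identity $\int_{L'}\mathrm{Im}\,\Omega=\int_L\mathrm{Im}\,\Omega=O(\epsilon)$ gives $\|\theta_{L'}\|_{L^1}\le C\epsilon$. Part (ii) then gives $\mathbf d\le C\epsilon^{1/n}$, which still improves all four estimates.

A *special Lagrangian cycle* is an integral $n$-cycle, possibly zero, whose oriented tangent planes are almost everywhere Lagrangian with $\theta=0$. It is *indecomposable* if it is nonzero and is not a sum of two nonzero special Lagrangian cycles.

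**Theorem C.** *Let $L_i,L_i'$ be branes of uniformly bounded volume whose angles tend to $0$ in measure. Suppose $HF^0(L_i,L_i')\ne0$ or $HF^0(L_i',L_i)\ne0$ for each $i$, and that $L_i\to T$ and $L'_i\to T'$ as currents.*

*Then there is a nonzero special Lagrangian cycle $T_0$ such that $T-T_0$ and $T'-T_0$ are special Lagrangian cycles. If moreover $[T]=[T']$ in $H_n(X;\mathbb Q)$ and one of $T,T'$ is indecomposable, then $T=T'$.*

**Corollary D.** *Suppose $\gamma\in H_n(X;\mathbb Q)$ is not the sum of the classes of two nonzero special Lagrangian cycles. For each $\eta>0$ there is $\delta=\delta(X,\epsilon_0,\gamma,\eta)>0$ such that every admissible pair in the class $\gamma$ with $\|\theta_L\|_{L^1}+\|\theta_{L'}\|_{L^1}\le\delta$ satisfies $\mathbf d(L,L')\le\eta$.*

Corollary B answers Li's Question 2. Theorem C answers Question 4 when one limit is indecomposable, with no assumption on the singularities. For the classes it covers, Corollary D removes all dependence on regularity, though without a rate. When both limits are decomposable, I prove only that they share a component. The constants come from compactness arguments and are not effective.

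### 1.4. Method

Raising the angle by a subharmonic Hamiltonian and then averaging over perturbations is the strategy of [Li], which credits the averaging to Arnold. We retain the Jacobian in this average, as in the Alexandrov–Bakelman–Pucci estimate (§3).

We construct the Hamiltonian by Hahn–Banach duality, in the manner of Sullivan and of Harvey and Lawson [HL2]. This works on singular sets (§4).

The linear rate comes from a height estimate relative to the special Lagrangian with the same flux (§5). Floer theory then only has to compare two points of a finite-dimensional moduli space (§6).

## 2. Preliminaries

**Floer theory.** At a transverse intersection of $L_1$ and $L_2$, choose unitary coordinates in which $TL_1=\mathbb R^n$ and $TL_2=\mathrm{diag}(e^{i\alpha_j})\mathbb R^n$, with $0<\alpha_j<\pi$. The degree of this point in $CF^*(L_1,L_2)$ is $\frac1\pi(\sum\alpha_j-\theta_{L_2}+\theta_{L_1})$. As in [Li], we use only the following consequence of the Hamiltonian invariance of Floer cohomology [FOOO].

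> **(F)** If $HF^0(L,L')\ne0$, and $\phi$ is the end of a Hamiltonian isotopy with $\phi L$ transverse to $L'$, then $\theta_{L'}-\theta_{\phi L}=\sum_j\alpha_j>0$ at some point of $\phi L\cap L'$.

**Special Lagrangian cycles.** The form $\mathrm{Re}\,\Omega$ is a calibration for the metric $e^{-2\rho/n}g$, and it calibrates exactly the special Lagrangian cycles [HL1]. These cycles are therefore area minimizing in that metric, and their mass measures add under sums. On their smooth part, the mean curvature with respect to $g$ is
$$H=-\nabla^\perp\rho.\tag{1}$$

By Almgren's theorem [Al], the support of such a cycle $Q$ is the disjoint union of a smooth embedded submanifold $\mathrm{Reg}\,Q$ and a closed set $\mathrm{Sing}\,Q$ of Hausdorff dimension at most $n-2$. By the constancy theorem, a connected smooth special Lagrangian of multiplicity one is indecomposable.

**McLean's theorem** ([Mc]; see [Jo, §8.4] for $\rho\neq0$). A closed smooth special Lagrangian $S_0$ lies in a smooth family of special Lagrangians
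$$S_b=\{\exp_u\nu_b(u):u\in S_0\}.$$
Here $b$ ranges over a ball about $0$ in $H^1(S_0;\mathbb R)$, the $\nu_b$ are normal fields, and $\nu_0=0$. The derivative $Y$ of $\nu_b$ at $0$ in a direction $\dot b$ satisfies $[\iota_Y\omega|_{S_0}]=\dot b$.

**Lower volume bound** ([Li, Proposition 2.6(1)], following Neves). There are $c,r_0>0$, depending only on $X$ and $\epsilon_0$, such that every almost calibrated $N$ satisfies
$$\mathrm{Vol}(N\cap B(x,r))\ge cr^n\qquad(x\in N,\ r\le r_0).\tag{2}$$

**Variation of the angle.** For $h\in C^\infty(X)$ and a Lagrangian plane $P$, put
$$\mathcal Dh(P)=\mathrm{tr}_P\nabla^2h-\langle\nabla\rho,\nabla h\rangle .$$
This is the derivative of the angle of $P$ under the flow of $Y=J\nabla h$. Indeed, $\nabla\Omega=-2\partial\rho\otimes\Omega$, so for an orthonormal basis $e_j$ of $P$,
$$\mathrm{Im}\frac{(\mathcal L_Y\Omega)(e_1,\dots,e_n)}{\Omega(e_1,\dots,e_n)}=d\rho(JY)+\sum_j\langle\nabla_{e_j}Y,Je_j\rangle=\mathcal Dh(P).$$
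On a smooth special Lagrangian $S$, (1) gives
$$\mathcal Dh(TS)=\Delta_\rho(h|_S),\qquad \Delta_\rho f:=e^{\rho}\,\mathrm{div}_S(e^{-\rho}\nabla^S f).\tag{3}$$

**Lemma 1.** *Let $N_i$ be Lagrangians of bounded volume with $\theta_{N_i}\to0$ in measure. A subsequence converges to a special Lagrangian cycle $T$, in the flat norm and as varifolds. If the $N_i$ are almost calibrated, this subsequence also converges to $\mathrm{spt}\,T$ in Hausdorff distance.*

*Proof.* By Federer–Fleming compactness, a subsequence converges in the flat norm to an integral cycle $T$. We may assume that the measures $e^{-\rho}\mathrm{vol}_{N_i}$ converge to a measure $\mu$. For smooth $\chi\ge0$,
$$\int\chi\,d\mu=\lim\int_{N_i}\chi\,\mathrm{Re}\,\Omega=T(\chi\,\mathrm{Re}\,\Omega)\le\int\chi e^{-\rho}\,d\|T\|\le\int\chi\,d\mu .$$
So $T$ is calibrated and the mass measures converge. Reshetnyak's continuity theorem gives varifold convergence. Hausdorff convergence follows from the convergence of measures and (2). ∎

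## 3. A contact inequality

**Proposition 2.** *Let $h\in C^\infty(X)$, and let $W\subset X$ be an open set such that $\mathcal Dh\ge2$ on all Lagrangian planes over $W$. There are $A,c,t_0>0$, depending only on $X$ and $h$, with the following property.*

*Let $L,L'$ be branes with $HF^0(L,L')\ne0$, and let $0<t\le t_0$. Put $\Theta(x,x')=\theta_{L'}(x')-\theta_L(x)$ and*
$$Z_t=\{(x,x')\in L\times L':\ \mathrm{dist}(x,x')\le At,\ \text{ and }\ (x\notin W\text{ or }\Theta(x,x')\ge t)\}.$$
*Then*
$$\int_{Z_t}\min\{1,\,t+|\Theta|\}^n\ \ge\ c\,t^{2n}.\tag{4}$$

*Proof.* Choose functions $h_1,\dots,h_m$ whose differentials span $T^*X$ at every point. Let $\mathbb B=\{w\in\mathbb R^m:|w|<\kappa t\}$, with $\kappa\le1$ to be chosen. For $w\in\mathbb B$, let $\phi_w$ be the time-one flow of $J\nabla(th+\sum w_jh_j)$. Then $\mathrm{dist}(x,\phi_wx)\le At$ for a fixed $A$.

The Lagrangian Grassmann bundle is compact, so
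$$\theta_{\phi_wL}(\phi_wx)=\theta_L(x)+t\,\mathcal Dh(T_xL)+O(\kappa t+t^2),\tag{5}$$
uniformly in $L$. Choose $\kappa$ and $t_0$ so that the error is at most $t$.

In normal coordinates at $x$, the derivative $a=\partial_w\phi_w(x)$ differs by $O(t)$ from the map $w\mapsto\sum w_jJ\nabla h_j(x)$. The latter is surjective, uniformly in $x$. After decreasing $t_0$, we therefore have $\det(aa^*)\ge c$. Moreover, each level set of $w\mapsto\phi_w(x)$ in $\mathbb B$ is a $1$-Lipschitz graph over a subset of an $(m-2n)$-plane. Hence
$$\mathcal H^{m-2n}\{w\in\mathbb B:\phi_w(x)=x'\}\le Ct^{m-2n}.\tag{6}$$

The set
$$M=\{(w,x,x')\in\mathbb B\times L\times L':\phi_w(x)=x'\}$$
is a smooth $m$-manifold. Its tangent space is given by $a\dot w+q(\dot x,\dot x')=0$, where $q(\dot x,\dot x')=d\phi_w\dot x-\dot x'$. Let $\pi_1:M\to\mathbb B$ and $\pi_2:M\to L\times L'$ be the projections. The map $\pi_2$ is a submersion. Splitting $TM$ into $\ker a$ and its orthogonal complement shows that the Jacobians satisfy
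$$\frac{\mathrm{Jac}\,\pi_1}{\mathrm{Jac}\,\pi_2}=\frac{|\det q|}{\sqrt{\det(aa^*)}}.\tag{7}$$

Let $M_0\subset M$ be the set where $\phi_wL$ meets $L'$ transversely at $x'$, with degree zero. By Sard's theorem and (F), $\pi_1(M_0)$ has full measure in $\mathbb B$.

On $M_0$ we have $\theta_{L'}(x')>\theta_{\phi_wL}(x')$. If $x\in W$, then (5) gives $\Theta(x,x')\ge t$. Thus $\pi_2(M_0)\subset Z_t$. Also, on $M_0$,
$$|\det q|\le C\prod_j\sin\alpha_j\le C\min\Big\{1,\sum_j\alpha_j\Big\}^n\le C\min\{1,t+|\Theta|\}^n .$$
Apply the area formula to $\pi_1$ and the coarea formula to $\pi_2$. With (6) and (7), this gives
$$ct^m\le\int_{M_0}\mathrm{Jac}\,\pi_1\le Ct^{m-2n}\int_{Z_t}\min\{1,t+|\Theta|\}^n.\qquad∎$$

## 4. Barriers and singular uniqueness

**Proposition 3.** *Let $Q$ be a special Lagrangian cycle. Let $K\subset\mathrm{spt}\,Q$ be a compact set containing no connected component of $\mathrm{Reg}\,Q$. Then there are $h\in C^\infty(X)$ and an open set $W\supset K$ such that $\mathcal Dh\ge2$ on all Lagrangian planes over $W$.*

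*Proof.* We may assume $K\ne\emptyset$. Let $G_K$ be the compact space of Lagrangian planes over $K$. By scaling and continuity, it suffices to find $h$ with $\mathcal Dh>0$ on $G_K$.

Suppose there is none. Then the subspace $\{\mathcal Dh|_{G_K}\}$ of $C(G_K)$ misses the open cone of positive functions. By the Hahn–Banach and Riesz theorems, there is a probability measure $V$ on $G_K$ with
$$\int\mathcal Dh\,dV=0\qquad\text{for all }h\in C^\infty(X).\tag{8}$$
Let $\mu$ be its projection to $K$. We show that $\mu=0$, which is a contradiction.

*The singular set.* Fix $z\in X$ and put $s=\mathrm{dist}(z,\cdot)$. Let $\varphi$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For small $r$, take the radial function $h$ with $\nabla h=\varphi(s/r)\nabla(s^2/2)$. Then
$$\mathcal Dh\ge(n-Cr)\varphi(s/r)+(s/r)\varphi'(s/r).$$
By (8), the function $I(r)=\int\varphi(s/r)\,d\mu$ satisfies $rI'\ge(n-Cr)I$. So $e^{Cr}r^{-n}I(r)$ is nondecreasing, and $\mu(B(z,r))\le Cr^n$ uniformly in $z$. Hence $\mu$ vanishes on $\mathcal H^n$-null sets, and in particular on $\mathrm{Sing}\,Q$.

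*The regular set.* Let $R$ be a component of $\mathrm{Reg}\,Q$. Each point of $R$ has a small neighbourhood $O$ with $O\cap\mathrm{spt}\,Q=O\cap R$. For $0\le\chi\in C_c^\infty(O)$, take $h=\frac12\chi\,\mathrm{dist}(\cdot,R)^2$. At points of $R$ we have $\mathcal Dh(P)=\chi\,\mathrm{tr}_P\Pi^\perp$, where $\Pi^\perp$ is the projection onto the normal space of $R$. Thus (8) forces $P=T_xR$ for $V$-almost every $(x,P)$ over $R$.

Now (3) and (8) give $\int_R\Delta_\rho f\,d\mu=0$ for all $f\in C_c^\infty(R)$. By elliptic regularity, $\mu|_R=ue^{-\rho}\mathrm{vol}_R$, where $u\ge0$ is smooth and $\Delta_\rho u=0$. The function $u$ vanishes on the nonempty open set $R\setminus K$. By the strong maximum principle, $u\equiv0$. There are countably many components, so $\mu=0$. ∎

**Proof of Theorem C.** After passing to a subsequence and possibly exchanging the two sequences, assume $HF^0(L_i,L_i')\ne0$. By Lemma 1, $T$ and $T'$ are special Lagrangian cycles, and the mass measures converge. Put
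$$Q=T+T',\qquad K=\mathrm{spt}\,T\cap\mathrm{spt}\,T'.$$
Then $Q$ is a special Lagrangian cycle with support $\mathrm{spt}\,T\cup\mathrm{spt}\,T'$.

We claim that $K$ contains a component of $\mathrm{Reg}\,Q$. If not, take $h,W$ from Proposition 3 and $A,t_0$ from Proposition 2. Fix $t\in(0,t_0]$ so small that the $(A+1)t$-neighbourhoods of $\mathrm{spt}\,T$ and $\mathrm{spt}\,T'$ meet only inside $W$.

Call $x\in L_i$ *good* if $\mathrm{dist}(x,\mathrm{spt}\,T)<t$ and $|\theta_{L_i}(x)|<t/2$. Define good points of $L_i'$ likewise, using $T'$. The points that are not good have volume tending to zero, and no pair of good points lies in $Z_t$. Since the total volumes are bounded, $\mathrm{Vol}(Z_t)\to0$. This contradicts (4) and proves the claim.

Let $R\subset K$ be such a component, and let $T_0$ be the current of integration over $R$ with the calibrated orientation. Its boundary is a flat $(n-1)$-chain supported in $\mathrm{Sing}\,Q$. A flat $(n-1)$-chain with $\mathcal H^{n-1}$-null support vanishes [Fe, 4.1.20]. So $T_0$ is a nonzero special Lagrangian cycle.

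By the constancy theorem, $T$ and $T'$ have constant nonnegative integer multiplicities along $R$. Both are at least $1$, because $R\subset K$. Hence $T-T_0$ and $T'-T_0$ are special Lagrangian cycles.

If $T$, say, is indecomposable, then $T=T_0$, so $T'-T$ is calibrated. If also $[T]=[T']$, then $(T'-T)(\mathrm{Re}\,\Omega)=0$, and therefore $T'=T$. ∎

**Proof of Corollary D.** Otherwise there are admissible pairs in the class $\gamma$ whose angles tend to $0$ in $L^1$, with $\mathbf d(L_i,L_i')>\eta$. By Lemma 1, along a subsequence they converge in all three distances to special Lagrangian cycles $T,T'$ in the class $\gamma$. These are nonzero since $\int_\gamma\mathrm{Re}\,\Omega>0$, and they are indecomposable by hypothesis. Theorem C gives $T=T'$, a contradiction. ∎

## 5. The height estimate

This section uses no Floer theory.

**Proposition 4.** *Let $S_0$ be a closed, connected, smooth embedded special Lagrangian. Let $N_i$ be almost calibrated Lagrangians converging to $S_0$ as currents, with $E(N_i)\to0$. Then there are $b_i\to0$ and a constant $C$ such that, for all large $i$,*
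$$\mathbf d(N_i,S_{b_i})\le CE(N_i)\tag{9}$$
*and*
$$\mathrm{Vol}(N_i\cap B(x,s))\le Cs^n\qquad\text{for all }x\in X,\ s\ge E(N_i).\tag{10}$$

*Proof.* All constants below are independent of $i$.

**Step 1: matching the flux.** Let $U$ be a small tubular neighbourhood of $S_0$. By Lemma 1, $N_i\to S_0$ in Hausdorff distance. So for large $i$ we have $N_i\subset U$. Since $H_n(U;\mathbb Z)=\mathbb Z$, convergence as currents also shows that $N_i$ is homologous to $S_0$ in $U$.

Write $\omega=d\lambda_0$ on $U$. For a Lagrangian $N\subset U$, define $\mathrm{Fl}(N)\in H^{n-1}(U;\mathbb R)^*$ by
$$\mathrm{Fl}(N)[\beta]=\int_N\lambda_0\wedge\beta.$$
This is well defined because $\lambda_0|_N$ is closed. The derivative of $b\mapsto\mathrm{Fl}(S_b)$ at $0$ sends $\dot b$ to the functional $[\beta]\mapsto\int_{S_0}\dot b\cup[\beta]$. By Poincaré duality, this derivative is an isomorphism. Since $\mathrm{Fl}(N_i)\to\mathrm{Fl}(S_0)$, there are $b_i\to0$ with $\mathrm{Fl}(S_{b_i})=\mathrm{Fl}(N_i)$.

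From now on write $N=N_i$, $S=S_{b_i}$, $E=E(N_i)$ and $\theta=\theta_{N_i}$. Let $\pi$ be the nearest-point projection to $S$. It is defined on a tubular neighbourhood of $S$ containing $U$. Write $x=\exp_{\pi(x)}\nu(x)$, and put
$$D=\max_N|\nu|.$$
The map $\pi|_N$ has degree one, so it is onto. Hence $D=d_H(N,S)$, and $D\to0$. We pull functions on $S$ back by $\pi$ without changing notation.

Let $\Phi_s(x)=\exp_{\pi(x)}(s\nu(x))$. For a closed form $\beta$ we have $\beta-\pi^*\beta=d\mathcal I\beta$, where
$$(\mathcal I\beta)(v_1,\dots)=\int_0^1\beta(\partial_s\Phi_s,d\Phi_sv_1,\dots)\,ds,\qquad|\mathcal I\beta|\le C\|\beta\|_{C^0}|\nu| .$$
Put $\lambda=\mathcal I\omega$ and $\Xi=\mathcal I(\mathrm{Im}\,\Omega)$. Since $S$ is special Lagrangian, $d\lambda=\omega$ and $d\Xi=\mathrm{Im}\,\Omega$.

The form $\lambda-\lambda_0$ is closed, and $\lambda$ vanishes on $S$. Also $N$ and $S$ are homologous in $U$ and have the same flux. Therefore
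$$\int_N\lambda\wedge\pi^*\beta=0\qquad\text{for every closed }(n-1)\text{-form }\beta\text{ on }S.\tag{11}$$

**Step 2: volume and tilt.** For $\chi\in C^\infty(S)$, Stokes' theorem applied to $\chi\,\mathcal I(\mathrm{Re}\,\Omega)$ gives
$$\Big|\int_N\chi\,\mathrm{Re}\,\Omega-\int_S\chi\,\mathrm{Re}\,\Omega\Big|=\Big|\int_N\chi\,(\mathrm{Re}\,\Omega-\pi^*\mathrm{Re}\,\Omega)\Big|\le CD\int_N|d\chi|.\tag{12}$$

Put $N(z,s)=N\cap\pi^{-1}B_S(z,s)$ and $m(s)=\sup_{z\in S}\mathrm{Vol}\,N(z,s)<\infty$. Covering balls in $S$ gives $m(2s)\le Cm(s)$. In (12), take a cutoff equal to $1$ on $B_S(z,s)$ and supported in $B_S(z,2s)$. Since $N$ is almost calibrated,
$$m(s)\le Cs^n+C_1(D/s)\,m(s).$$
The last term can be absorbed when $s\ge2C_1D$. As $m$ is nondecreasing, it follows that
$$m(s)\le Cs^n\qquad(s\ge D).\tag{13}$$

The $n$-dimensional Jacobian of $\pi$ on the ambient tubular neighbourhood is $1+\langle H,\nu\rangle+O(|\nu|^2)$. Also
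$$e^{-\rho\circ\pi}=e^{-\rho}\big(1+\langle\nabla\rho,\nu\rangle+O(|\nu|^2)\big).$$
The linear terms cancel by (1). Thus
$$\pi^*\mathrm{Re}\,\Omega=e^{-\rho}\big(1+O(|\nu|^2)\big)\,\xi,$$
where $\xi$ is a unit simple $n$-covector.

Let $\vec N$ be the unit $n$-vector orienting $N$, and put $\tau=|\vec N-\xi^\sharp|\le2$. Then $\xi(\vec N)=1-\tau^2/2$. The distance from $T_xN$ to $T_{\pi(x)}S$ in the Grassmann bundle is at most $C(D+\tau)$. On $N$ we have
$$\mathrm{Re}\,\Omega-\pi^*\mathrm{Re}\,\Omega=e^{-\rho}\big(\cos\theta-1+\tfrac12\tau^2+O(D^2)\big)\mathrm{vol}_N .$$
So (12) gives, for $\chi\ge0$,
$$\int_N\chi\tau^2\le C\int_N\chi(\theta^2+D^2)+CD\int_N|d\chi|.\tag{14}$$

Suppose $E\le D\le s\le2\,\mathrm{diam}\,S$. By Hölder's inequality and (13), $\int_{N(z,2s)}\theta^2\le CE^2s^{n-2}$. Then (14) gives $\int_{N(z,s)}\tau^2\le CDs^{n-1}$. By Cauchy–Schwarz,
$$\int_{N(z,s)}(D+\tau)\le Cs^n(D/s)^{1/2}.\tag{15}$$

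**Step 3: averages of the height.** Suppose $D>0$ and $E\le D\le r\le\mathrm{diam}\,S$. Let $\zeta$ be a smooth $(n-1)$-form on $S$, supported in $B_S(z,r)$, with $|\zeta|+r|d\zeta|\le r^{-n}$. We claim that
$$\Big|\int_N\lambda\wedge\pi^*\zeta\Big|\le CE+CD\,(D/r)^{1/2}.\tag{16}$$

Let $G(u,v)$ be the Green function of the operator $f\mapsto d(e^{-\rho}{*df})$ on the connected manifold $S$. The standard estimates
$$|\nabla_uG|+|\nabla_vG|\le C\,\mathrm{dist}(u,v)^{1-n},\qquad|\nabla_u\nabla_vG|\le C\,\mathrm{dist}(u,v)^{-n}$$
hold uniformly, because $S$ stays in a compact smooth family. Put
$$f(u)=\int_SG(u,\cdot)\,d\zeta=-\int_Sd_vG(u,\cdot)\wedge\zeta .$$
Then $d(e^{-\rho}{*df})=d\zeta$, and
$$|f|\le C(r+\mathrm{dist}(\cdot,z))^{1-n},\qquad|df|\le C(r+\mathrm{dist}(\cdot,z))^{-n}.\tag{17}$$
To bound $df$ on $B_S(z,2r)$, use the first formula for $f$. For the other bounds, use the second.

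For $x\in N$, let $\eta(x)=\iota_{\nu(x)}\omega|_{T_{\pi(x)}S}$. On a special Lagrangian plane, direct evaluation gives
$$\iota_\nu\mathrm{Im}\,\Omega|_{TS}=-e^{-\rho}{*\eta}.$$
In a chart, $\partial_s\Phi_s=\nu+O(D^2)$, and $d\Phi_s(v)=d\pi(v)+O(D+\tau)$ for unit vectors $v\in T_xN$. By the definition of $\mathcal I$, we therefore have, pointwise on $TN$,
$$\lambda=\pi^*\eta+O(D(D+\tau)),\qquad\Xi=-\pi^*(e^{-\rho}{*\eta})+O(D(D+\tau)).$$
Since $\eta\wedge*df=df\wedge*\eta$, it follows that on $N$
$$\lambda\wedge\pi^*(e^{-\rho}{*df})=-df\wedge\Xi+O\big(|df|\,D(D+\tau)\big).$$
Apply (11) to the closed form $\zeta-e^{-\rho}{*df}$, and then use Stokes' theorem. This yields
$$\int_N\lambda\wedge\pi^*\zeta=\int_Nf\,\mathrm{Im}\,\Omega+O\Big(D\int_N|df|(D+\tau)\Big).\tag{18}$$

By (17), the set $\{x\in N:|f|>\ell\}$ lies in $N(z,s)$ with $s=(C/\ell)^{1/(n-1)}$, and it is empty unless $s\ge r$. By (13), its volume is at most $C\ell^{-n/(n-1)}$. Hence every measurable set $\Sigma\subset N$ satisfies
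$$\int_\Sigma|f|\le\int_0^\infty\min\{\mathrm{Vol}\,\Sigma,\ C\ell^{-n/(n-1)}\}\,d\ell\le C(\mathrm{Vol}\,\Sigma)^{1/n}.$$
Taking $\Sigma=\{|\theta|>s\}$ and integrating in $s$ gives $\int_N|f||\theta|\le CE$. This bounds the first term in (18).

For the error term, sum over the dyadic radii $s=2^kr\le2\,\mathrm{diam}\,S$. By (15) and (17),
$$\int_N|df|(D+\tau)\le C\sum_{k\ge0}\Big(\frac D{2^kr}\Big)^{1/2}\le C(D/r)^{1/2}.$$
This proves (16).

**Step 4: $D\le CE$.** Otherwise, along a subsequence, $D>0$ and $E/D\to0$. Choose a point of $N$ at which $|\nu|=D$, and let $z\in S$ be its projection. Take unitary normal coordinates $x+iy$ at $z$, with $T_zS=\mathbb R^n$ as oriented planes, and dilate them by $1/D$.

The rescaled metrics, and the forms $D^{-2}\omega$ and $D^{-n}e^{\rho(z)}\Omega$, converge locally smoothly to the standard structure on $\mathbb C^n$. Likewise, locally smoothly,
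$$S\to\mathbb R^n,\qquad\pi\to(x+iy\mapsto x),\qquad D^{-2}\lambda\to-\sum_j y_j\,dx_j.$$

By (13), the rescaled submanifolds $N$ have locally bounded volume. Their angles have $L^n$ norm at most $E/D\to0$. The proof of Lemma 1 is local, so a subsequence converges, as currents and as measures, to a special Lagrangian locally integral cycle $T_\infty$ supported in $\{|y|\le1\}$. The bound (2) is scale invariant. Hence the support of $T_\infty$ contains a point $ia$ with $a\in\mathbb R^n$ and $|a|=1$.

For $\ell\ge1$, apply (12) with a cutoff equal to $1$ on $B_S(z,\ell D)$ and supported in $B_S(z,(\ell+\sqrt\ell)D)$. Using (13) and passing to the limit gives
$$\|T_\infty\|\{|x|<\ell\}\le\omega_n\ell^n+C\ell^{n-1/2},$$
where $\omega_n$ is the volume of the unit ball in $\mathbb R^n$. So the area minimizing cycle $T_\infty$ has density at most one at infinity. By the monotonicity formula, it is a cone of density one about $ia$. By Allard's theorem, it is a plane of multiplicity one. Since it lies in $\{|y|\le1\}$, we conclude that $T_\infty=\mathbb R^n+ia$.

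Choose a smooth $(n-1)$-form $\zeta_0$, compactly supported in $\{|x|<\frac12\}\subset\mathbb R^n$, with
$$\int_{\mathbb R^n}\Big(-\sum_j a_jdx_j\Big)\wedge\zeta_0=1.$$
Fix $R\ge1$. Let $\zeta_R$ be the pullback of $\zeta_0$ by $x+iy\mapsto x/R$. Put $r=RD$, and define $\zeta=r^{-1}\zeta_R|_S$ near $z$, extended by zero.

For large $i$, the form $\zeta$ is supported in $B_S(z,r)$. In the original metric it satisfies $|\zeta|+r|d\zeta|\le Cr^{-n}$, with $C$ independent of $R$. By the convergence above,
$$\frac1D\int_N\lambda\wedge\pi^*\zeta=\frac1R\int_ND^{-2}\lambda\wedge\pi^*\zeta_R\ \longrightarrow\ \frac1R\int_{\mathbb R^n}\Big(-\sum_j a_jdx_j\Big)\wedge\zeta_R=1 .$$
Now (16) gives $1\le CR^{-1/2}$, which is false for large $R$. Thus $D\le CE$.

**Step 5: the other distances.** Estimate (10) follows from (13) and Step 4. The current $\Phi_\#([0,1]\times N)$ has boundary $N-S$ and mass at most $CD$. So $\mathcal F(N-S)\le CE$.

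Taking $\chi=1$ in (14) gives $\int_N\tau^2\le CE^2$. On $N$ we have $\pi^*\mathrm{vol}_S=(1+O(D+\tau))\mathrm{vol}_N$. Since $\pi|_N$ has degree one, every test function $F$ for $\mathbf F$ satisfies
$$\Big|\int_NF(x,T_xN)-\int_SF(u,T_uS)\Big|\le C\int_N(D+\tau)\le CE .$$
This proves (9). ∎

## 6. Proof of Theorem A

Suppose the theorem fails. Then there are admissible pairs with
$$\mathbf d(L_i,L_i')>iE_i,\qquad E_i=E(L_i)+E(L_i').\tag{19}$$
In case (a), the $L_i$ are $\Lambda$-regular. In case (b), $\mathcal F(L_i-S_0)\to0$. In both cases $\int_{L_i}\mathrm{Re}\,\Omega$ is bounded, so all the volumes are bounded. Hence $\mathbf d(L_i,L_i')$ is bounded and $E_i\to0$.

In case (a), Arzelà–Ascoli gives a subsequence of $L_i$ converging in $C^1$, with multiplicity one, to a connected embedded $C^{1,1}$ submanifold $S_0$. This submanifold is special Lagrangian, hence smooth by elliptic regularity.

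So in both cases $L_i\to S_0$, and $S_0$ is indecomposable. By Lemma 1 and Theorem C, also $L_i'\to S_0$ along a subsequence. The situation is now symmetric, so we may assume $HF^0(L_i,L_i')\ne0$.

Proposition 4 gives $b_i,b_i'\to0$ with
$$\mathbf d(L_i,S_{b_i})+\mathbf d(L_i',S_{b_i'})\le CE_i.$$
Put $\delta_i=|b_i-b_i'|$. Since $\mathbf d(S_b,S_{b'})\le C|b-b'|$, (19) implies that $\delta_i>0$ for large $i$ and that $E_i/\delta_i\to0$.

Along a subsequence, $(b_i-b_i')/\delta_i$ converges to a unit vector. Then $(\nu_{b_i}-\nu_{b_i'})/\delta_i$ converges uniformly to a normal field $Y\not\equiv0$ on $S_0$. The set $K=\{Y=0\}$ is a proper compact subset of the connected manifold $S_0$. Take $h$ and $W\supset K$ from Proposition 3, and take $A$ from Proposition 2.

We claim that, for some $c_1>0$ and all large $i$,
$$\mathrm{dist}(L_i\setminus W,\ L_i')\ge c_1\delta_i.\tag{20}$$
On a tubular neighbourhood of $S_0$, consider the uniformly Lipschitz functions
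$$\psi_i(\exp_uv)=|v-\nu_{b_i'}(u)|.$$
On $L_i'$ we have $\psi_i\le CE_i=o(\delta_i)$. At a point $\exp_uv\in L_i$ we have $\psi_i=\delta_i(|Y(u)|+o(1))$, uniformly. Now $L_i\to S_0$ in Hausdorff distance, and $Y$ has no zero on the compact set $S_0\setminus W$. So $|Y(u)|$ has a positive lower bound on $L_i\setminus W$ for large $i$. This proves (20).

Apply Proposition 2 with $t=c_1\delta_i/(2A)$. By (20), every pair $(x,x')\in Z_t$ has $x\in W$, and hence $\Theta(x,x')\ge t$. Therefore
$$ct^{2n}\le C\iint_{\mathrm{dist}(x,x')\le At}\big(|\theta_{L_i}(x)|^n+|\theta_{L_i'}(x')|^n\big).$$
For large $i$ we have $At\ge E_i$, so (10) applies to both Lagrangians. The right side is then at most
$$Ct^n\big(\|\theta_{L_i}\|_{L^n}^n+\|\theta_{L_i'}\|_{L^n}^n\big)\le Ct^nE_i^n .$$
Thus $\delta_i\le CE_i$, contradicting $E_i/\delta_i\to0$. ∎

## 7. Proof of Corollary B

### Upper bounds

Let $N$ be $L$ or $L'$, and put $v(s)=\mathrm{Vol}\{|\theta_N|>s\}$. This function is uniformly bounded, and it vanishes for $s\ge\pi/2$.

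In (i), $v(s)\le\epsilon^n$ for $s\ge\epsilon$, so $E(N)\le C\epsilon$. This also covers $p=\infty$ in (ii).

For finite $p$, Chebyshev's inequality gives $v(s)\le(\sigma/s)^p$. If $p<n$, then
$$E(N)\le\int_0^{\pi/2}(\sigma/s)^{p/n}\,ds\le C\sigma^{p/n}.$$
If $p>n$, then
$$E(N)\le C\sigma+\int_\sigma^\infty(\sigma/s)^{p/n}\,ds\le C\sigma.$$
If $p=n$, Hölder's inequality gives
$$E(N)\le C\sigma+\Big(\int_0^\infty s^{n-1}v(s)\,ds\Big)^{1/n}\Big(\int_\sigma^{\pi/2}\frac{ds}s\Big)^{1-1/n}\le C\sigma\Big(\log\frac1\sigma\Big)^{1-1/n}.$$
Theorem A now gives all the stated bounds.

### Optimality

Let $X=\mathbb C^n/(\mathbb Z^n+i\mathbb Z^n)$ and $L=\mathbb R^n/\mathbb Z^n$. Since $\pi_2(X,L)=0$, the torus $L$ is unobstructed and $HF^0(L,L)\ne0$.

Let $L'$ be the graph of $\nabla u$, where $u$ is periodic and has small $C^2$ norm. It is Hamiltonian isotopic to $L$, so $(L,L')$ is admissible. Moreover,
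$$|\theta_{L'}|\le C|\nabla^2u|,\qquad d_H(L,L')=\max|\nabla u|.$$
Both one-sided distances are comparable to $\max|\nabla u|$, because $L'$ is a $1$-Lipschitz graph.

Fix $u_0\in C_c^\infty(B_{1/2})$ with $u_0=x_1$ on $B_{1/4}$, and fix a small constant $c_0>0$. The following functions are defined on $B_{1/2}$ and extended by zero on the torus.

*Part (i), and $p>n$.* Take $u=c_0\epsilon u_0$. Then $|\theta_{L'}|\le\epsilon$, and both one-sided distances are at least $c\epsilon$. The test function $\min\{1,\mathrm{dist}(\cdot,L)\}$ gives $\mathbf F(L,L')\ge c\epsilon$.

For the flat norm, fix a smooth $n$-form equal to $\langle y,\nabla u_0(x)\rangle\,dx_1\wedge\dots\wedge dx_n$ near $L$. Its integral over $L'-L$ is $c_0\epsilon\int|\nabla u_0|^2$. Hence $\mathcal F(L-L')\ge c\epsilon$.

*The case $p<n$.* Take $u=c_0r^2u_0(x/r)$ with $r\to0$. Then $\sigma\le Cr^{n/p}$, so $d_H\ge cr\ge c'\sigma^{p/n}$.

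*The case $p=n$.* Take
$$u=\eta\sum_{k=1}^m2^{-k}u_0(2^kx),\qquad\eta=c_02^{-m},\qquad m\to\infty.$$
The Hessians of the summands are supported in annuli with disjoint interiors. So $|\nabla^2u|\le Cc_0$ and $\sigma\le C\eta m^{1/n}$. The function $\sigma(\log\frac1\sigma)^{1-1/n}$ is increasing for small $\sigma$. Therefore
$$\sigma\Big(\log\frac1\sigma\Big)^{1-1/n}\le C\eta m=C|\nabla u(0)|\le Cd_H(L,L').\qquad∎$$

**Remark.** Under the hypothesis $HF^0\ne0$, the connectedness and indecomposability assumptions cannot simply be omitted. Take three distinct parallel copies $L_0,L_1,L_2$ of the torus above. Then $(L_0\sqcup L_1,\ L_0\sqcup L_2)$ is an admissible pair of distinct special Lagrangians. They share exactly one component, as Theorem C permits.
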